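\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Imag}{Im}

\title[Serre vanishing for Bridgeland stability]{Serre vanishing and framing functors for Bridgeland stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex projective scheme of any dimension, equipped with one of the stability conditions constructed by C.~Li. Consider all objects $E$ of bounded mass whose phases lie in a fixed closed interval of length less than $1$. We construct a single perfect complex $W$ such that every $R\Gamma(X,E\otimes W)$ is concentrated in degree $0$. Hence framing functors exist for these stability conditions. We also construct them for tilt stability. Finally, we extend Faltings' theorem on bundles over curves: every semistable object has an orthogonal object of the expected class.

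The main tool is a Grauert--M\"ulich theorem for curves of autoequivalences.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{} On a bounded family of coherent sheaves, and for $k\gg0$, Serre's theorems make $E\mapsto H^0(X,E(k))$ an exact and faithful functor which sends families to vector bundles. Much of the theory of moduli of sheaves rests on this functor. It presents the moduli stacks as quotients, and it defines Joyce--Song pairs. Under the name of a \textit{framing functor}, it is the basic input of Joyce's wall-crossing theory \cite{Joy}.

The rank reduction of Feyzbakhsh and Thomas \cite{FT}, and Karpov's version of it for Fano $3$-folds \cite{Kar}, pass through moduli of complexes. Karpov names the lack of a framing functor as the obstacle to using Joyce's theory there \cite[Subsection 1.5]{Kar}. Karpov and Moreira developed their $K$-theoretic wall-crossing to get around it, and left open whether such functors should be expected at all \cite[Section 1]{KM}.

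We show that they exist, by proving Serre vanishing for Bridgeland semistable objects.

\subsection{} Line bundles are of no use for this purpose. A semistable complex on an $n$-fold can have $n$ cohomology sheaves, and $R\Gamma(E(k))$ sees all of them.

The earlier constructions known to us compare semistable complexes with classical objects, mainly on surfaces. They use quiver representations on $\mathbb P^2$ \cite{ABCH}, sheaves on a Fourier--Mukai partner of a K3 or abelian surface \cite{BM,MYY}, or restriction to curves on the Uhlenbeck wall \cite{Taj}. In arbitrary dimension, stability conditions have recently been constructed \cite{Li,LLL}, and their moduli spaces shown to be proper \cite{LLL} and projective \cite{Proj}. We are not aware of an earlier vanishing theorem in this generality.

\subsection{} We fix an elliptic curve $Y$ and a number $z=b+ia$ with $a\in\mathbb Q_{>0}$, $b\in\mathbb Q$. Let $h_j\in H^2(Y^n)$ be the point class of the $j$-th factor. By \cite{Liu} and \cite[Theorem 4.5]{LMPSZ}, there is a stability condition $\sigma_n=(Z_n,\cP_n)$ on $D^b(Y^n)$ with
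$$Z_n(E)=-\int_{Y^n}e^{-z(h_1+\dots+h_n)}\ch(E),$$
for which points are stable of phase $1$. It has the support property with respect to the numbers $\int\prod_{j\in J}h_j\cdot\ch(E)$, $J\subset\{1,\dots,n\}$. For $n=1$ it is slope stability.

Let $\pi\colon Y^n\to(\mathbb P^1)^n\to\mathbb P^n$ be the quotient map, and let $X$ be a complex projective scheme. We call a stability condition $\sigma=(Z,\cP)$ on $D^b(X)$ \textit{standard} if, for some finite morphism $f\colon X\to\mathbb P^n$,
$$Z=Z_n\circ\pi^*f_*,\qquad \cP(\phi)=\{E\mid \pi^*f_*E\in\cP_n(\phi)\}.$$
These are Li's stability conditions. They exist on every $X$ \cite{Li,LLL}. We call $\theta\in\mathbb R$ \textit{admissible} if $\tan\pi\theta\in\mathbb Q\cup\{\infty\}$.

\subsection{} Our main result is the following.

\begin{thm}\label{serre}\textit{Let $\sigma$ be standard, let $\theta$ be admissible, let $I\subset(\theta,\theta+1)$ be a closed interval, and let $\Lambda>0$. There are a perfect complex $W$ on $X$ and a number $\lambda>0$ such that}
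\begin{equation}\label{class}
\chi(X,-\otimes W)=\lambda\Imag\big(e^{-i\pi\theta}Z(-)\big),
\end{equation}
\textit{and $H^j(X,E\otimes W)=0$ for all $j\ne0$ and all $E\in\cP(I)$ with $|Z(E)|\le\Lambda$.}
\end{thm}

Every closed interval of length less than $1$ is allowed here. Length $1$ is impossible, as the pair $E$, $E[1]$ shows. We deduce the theorem from a comparison with the elliptic curve.

\begin{thm}\label{curve}\textit{Let $\sigma$ be standard, and let $\Lambda,\varepsilon>0$. There is a Fourier--Mukai functor $\Theta\colon D^b(X)\to D^b(Y)$ with perfect kernel such that $Z_1\circ\Theta$ is a positive multiple of $Z$, and $\Theta(E)\in\cP_1[\phi-\varepsilon,\phi+\varepsilon]$ for all $\phi$ and all $E\in\cP(\phi)$ with $|Z(E)|\le\Lambda$.}
\end{thm}

For the phase $\theta$ itself we obtain the analogue of Faltings' theorem \cite{Fal}. For sheaves in higher dimension, such statements are proved in \cite{ACK,HP}.

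\begin{thm}\label{faltings}\textit{Let $\sigma$ be standard, and let $E$ be semistable of phase $\theta$. There is a perfect complex $W$ which satisfies \eqref{class} for some $\lambda>0$ and has $R\Gamma(X,E\otimes W)=0$.}
\end{thm}

The papers \cite{FT,Kar} use the tilt $\A_b$ of $\operatorname{Coh}X$ at a slope $b\in\mathbb R$. This case is much easier, and we treat it separately.

\begin{thm}\label{tilt}\textit{Let $X$ be a smooth polarized variety, and let $\mathcal E$ be a bounded set of nonzero objects of $\A_b$. There is a perfect complex $W$ such that $R\Gamma(X,E\otimes W)$ is nonzero and concentrated in degree $0$ for all $E\in\mathcal E$.}
\end{thm}

\begin{cor}\label{framing}\textit{Let $\mathcal E$ be either a bounded set of objects of $\A_b$, or the set of all $\tau$-semistable objects of a given phase in finitely many given classes. Here $\tau$ is any stability condition whose slicing has distance less than $\frac12$ from a standard one.}

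a) \textit{There is a framing functor $E\mapsto H^0(X,E\otimes W)$ for $\mathcal E$. That is, the functor is faithful on $\mathcal E$, is exact on the extension closure of $\mathcal E$, and sends families of such objects to vector bundles whose rank depends only on the numerical class.}

b) \textit{If $\tau$ also lies in the distinguished component of \cite{LLL}, each moduli stack of $\tau$-semistable objects of fixed class and phase is a quotient $[\mathcal R/\mathrm{GL}_N]$ of a quasi-projective scheme. Its good moduli space is a GIT quotient of $\mathcal R$.}
\end{cor}

A framing functor is the extra hypothesis in the comparison of $\varepsilon$-classes with Joyce's classes in \cite{KM}. We do not revisit the other assumptions of \cite{Joy}. We also make no claim about stability conditions far from the standard ones.

\subsection{Outline.} We lower the dimension of $Y^n$ one step at a time. Translations and degree $0$ line bundles form an abelian variety of autoequivalences. If we move an object $F$ along a curve $C$ in it, we get a family over $C$. For a suitable class of $C$, the degree of this family is the function $\Imag(e^{-i\pi\theta}Z_n(F))$ which tests stability.

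A Grauert--M\"ulich argument bounds the instability of the family by that of $F$, up to an error which depends only on the genus of $C$ and the mass of $F$. Composing $C$ with multiplication by $m$ multiplies all degrees by $m^2$ and keeps the genus, so the error becomes negligible. Multiplication maps are used in a similar spirit in \cite{BMS}. For Theorem \ref{faltings} no error is allowed, and we remove it by Flenner's method \cite{Fle}.

\subsection{The contents of the paper.} Section \ref{prep} lists the results we use. Section \ref{gmsec} proves the Grauert--M\"ulich theorem. Section \ref{twist} compares $\sigma_n$ with its twists. Section \ref{red} proves Theorems \ref{serre} and \ref{curve}, and Section \ref{orth} proves Theorem \ref{faltings}. Section \ref{mod} treats tilt stability and moduli.

\section{Preparation}\label{prep}

\subsection{Some notation} All functors are derived. Stability conditions are numerical and have the support property. We write $\cP(I)$ for the objects whose Harder--Narasimhan (HN) factors have phases in $I$. As in \cite[Lemma 6.1]{Bri}, for two slicings we have
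\begin{equation}\label{swap}
\cP(\phi)\subset\cP'[\phi+\alpha,\phi+\beta]\ \ \forall\phi\quad\Longrightarrow\quad\cP'(\phi)\subset\cP[\phi-\beta,\phi-\alpha]\ \ \forall\phi.
\end{equation}
If $Z$ takes values in $\mathbb Q(i)$ and $\theta$ is admissible, then $\cP(\theta,\theta+1]$ is noetherian \cite[Proposition 5.0.1]{AP}.

A stable sheaf $V$ on $Y$ has $Z_1(V)=-\deg V+z\rk V$ and a phase $\phi(V)\in(0,1]$. For $n\ge2$ we write $Y^n=Y^{n-1}\times Y$, with first projection $\mathrm{pr}$. We denote by $E|_y$ the restriction to $Y^{n-1}\times\{y\}$. Then
\begin{equation}\label{Zpf}
Z_n=Z_p-zZ_f,\qquad Z_p(E):=Z_{n-1}(\mathrm{pr}_*E),\quad Z_f(E):=Z_{n-1}(E|_y).
\end{equation}

\subsection{Stability conditions on $Y^n$} The following hold for every stability condition $(Z,\cP)$ on $Y^n$.

(S1) It is invariant under translations and under $\Pic^0$ \cite[Theorem 3.5.1]{Pol}.

(S2) Points are stable of a common phase. This phase and $Z$ determine the stability condition \cite[Theorem 1.1]{LMPSZ}.

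(S3) If an object is supported on $Y^{n-1}\times\{y\}$, so are its HN factors \cite[Section 3]{LMPSZ}.

(S4) Let $\iota$ be a finite morphism from a smooth variety to $Y^n$, with $\iota_*\cO\otimes\cP(\phi)\subset\cP(\ge\phi)$ for all $\phi$. Then $Z\circ\iota_*$ and the categories $\{F\mid\iota_*F\in\cP(\phi)\}$ form a stability condition \cite[Corollary 2.2.2]{Pol}.

\subsection{The results of Abramovich--Polishchuk}\label{APsec} Let $T$ be a smooth projective variety, and let $\A\subset D^b(T)$ be the noetherian heart of a bounded $t$-structure. For a smooth quasi-projective variety $S$, let $p\colon T\times S\to T$ be the projection, and put $F_S=p^*F$. By \cite[Sections 2--3]{AP} and \cite{Pol}, there is a noetherian heart $\A_S\subset D^b(T\times S)$ with the following properties.

(A1) If $S$ is projective, then $M\in\A_S$ if and only if $p_*M(k)\in\A$ for $k\gg0$.

(A2) Flat pull-backs and finite push-forwards along maps of the bases are $t$-exact, and so are tensor products with vector bundles on $S$. A subobject over an open subset of $S$ extends to $S$.

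(A3) If $M\in\A_S$, then $M|_s\in\A$ for a dense set of points $s$ \cite[Proposition 3.5.3]{AP}.

By taking direct sums, (A3) applies to finitely many objects at once.

\begin{lemma}\label{fibre} $M\in D^{\le0}$ if and only if $M|_s\in D^{\le0}$ for all $s\in S$.
\end{lemma}

\begin{proof} Let $N\in\A_S$, and let $D=\{x=0\}$ be a smooth divisor near $s$. The push-forward of $N|_D$ is the cone of $x\colon N\to N$. So $N|_D$ lies in degrees $-1,0$, and induction gives one implication.

For the other, it suffices to show that $H^0(N|_s)=0$ forces $N=0$ near $s$. By induction on $\dim S$, we have $H^0(N|_D)=0$ near $s$. There $x$ is a surjective endomorphism of a noetherian object, hence an isomorphism. So $N|_D=0$, and the support of $N$ misses $T\times\{s\}$.
\end{proof}

In particular, all pull-backs are right $t$-exact, and $(\A_S)_{S'}=\A_{S\times S'}$ for projective $S$.

\smallskip\noindent\textbf{Convention.} From now on $T=Y^n$, and $\A$ is invariant under translations and $\Pic^0(T)$. We fix a linear form $r$ on $H^*(T,\mathbb Q)$ such that $r(F):=r(\ch F)\in\mathbb Z_{\ge0}$ for all $F\in\A$. We put $\rk M=r(M|_s)$, which does not depend on $s$.
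\smallskip

A \textit{family of symmetries} over $S$ is an autoequivalence $\Phi(M)=t^*M\otimes L$ of $D^b(T\times S)$. Here $t$ is a fibrewise translation, and $L$ is a line bundle which lies in $\Pic^0(T)$ on each fibre. Such a $\Phi$ preserves ranks, and it is $t$-exact by Lemma \ref{fibre}.

\section{The Grauert--M\"ulich-type statement}\label{gmsec}

\subsection{Slopes over a curve} Let $C$ be a smooth projective curve of genus $g\ge1$. For $M\in\A_C$ we put
$$\chi(M)=r(p_*M),\qquad h^j(M)=r(H^j(p_*M)),\qquad\mu(M)=\chi(M)/\rk M,$$
with $\mu=+\infty$ in rank $0$. A twist by a line bundle $L$ adds $\rk M\cdot\deg L$ to $\chi$. By (A1), $\rk\ge0$, and $\chi\ge0$ in rank $0$. Since $\A_C$ is noetherian and ranks are integers, HN filtrations exist, just as for sheaves. We write $\mu^\pm$ for the extreme slopes.

We call $M$ \textit{torsion-free} if it has no nonzero subobject of rank $0$. Then $M|_c\in\A$ for every $c$, because the kernel of $M(-c)\to M$ has rank $0$.

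\begin{lemma}\label{van} For $M\in\A_C$, the object $p_*M$ lies in degrees $0$ and $1$.

a) If $\mu^+(M)<1-g$, then $H^0(p_*M)=0$.

b) If $\mu^-(M)>g-1$, then $h^1(M)=0$.
\end{lemma}

\begin{proof} The first claim follows by adjunction and Serre duality, since $p^*$ and $p^*(-)\otimes\omega_C$ are $t$-exact. Fix $U\in\A$ and a line bundle $L$ with $R\Gamma(C,L)=0$. A quotient $N$ of $U_C$ has $H^1(p_*(N\otimes L))=0$, so $\chi(N)\ge(1-g)\rk N$. In the same way, a subobject $N$ of $U_C\otimes\omega_C$ has $\chi(N)\le(g-1)\rk N$.

a) Take $U=H^0(p_*M)$. By the first inequality, the adjoint map $U_C\to M$ has zero image. Hence $U=0$.

b) Let $U$ be the quotient of $H^1(p_*M)$ by its largest subobject with $r=0$. Let $N$ be the image of the dual map $M\to U_C\otimes\omega_C$. The second inequality forces $\rk N=\chi(N)=0$. For $k\gg0$, the subobject $p_*N(k)\subset U\otimes H^0(\omega_C(k))$ then has $r=0$, so it vanishes. Thus $N=0$ and $U=0$.
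\end{proof}

\subsection{Subobjects of an orbit}

\begin{lemma}\label{horiz} Let $\Phi$ be a family of symmetries over a projective $S$, and let $F\in\A$. Let $0\to N\to\Phi(F_S)\to Q\to0$ be exact in $\A_S$, with $\Hom(N,Q\otimes\Omega_S)=0$. Let $s$ be a point with $N|_s,Q|_s\in\A$. Then $F'=(\Phi^{-1}N)|_s$ is a subobject of $F$, and $\ch N=\ch\Phi(F'_S)$.
\end{lemma}

\begin{proof} We may assume that $\Phi$ is the identity. The component of the Atiyah class along $S$ is a natural transformation $M\to M\otimes\Omega_S[1]$ which vanishes on $F_S$. By naturality, its value on $N$ factors through a map $N\to Q\otimes\Omega_S$, so it is zero.

Now $\ch_k(N)$ is a multiple of the trace of the $k$-th power of the Atiyah class \cite[Section 10.1]{HL}. It therefore lies in
$$H^k(T\times S,p^*\Omega_T^k)=\bigoplus_jH^{k,k-j}(T)\otimes H^{0,j}(S).$$
As $\ch_k(N)$ is real, only $j=0$ contributes. So $\ch N$ is pulled back from $T$.
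\end{proof}

\begin{proposition}\label{GM} Let $\Phi$ be a family of symmetries over $C$. Let $0\ne F\in\A$ with $r(F)\le\rho$, and let $\alpha\in\mathbb R$.

a) If $\mu(\Phi(F'_C))\le\alpha$ for all nonzero subobjects $F'$ of $F$, then $\mu^+(\Phi(F_C))\le\alpha+2g\rho$.

b) If $\mu(\Phi(F''_C))\ge\alpha$ for all nonzero quotients $F''$ of $F$, then $\mu^-(\Phi(F_C))\ge\alpha-2g\rho$.
\end{proposition}

\begin{proof} Cut the HN filtration of $\Phi(F_C)$ into blocks, at the steps where the slope drops by more than $2g-2$. At such a step $N$, the quotient $Q$ is torsion-free and $\Hom(N,Q\otimes\omega_C)=0$. All fibres of $Q$, and hence of $N$, lie in $\A$, and some fibre of $N$ is nonzero.

By Lemma \ref{horiz}, the first block has the class of $\Phi(F'_C)$ for a nonzero subobject $F'$. The last block has the class of $\Phi(F''_C)$ for a quotient $F''$. A block of finite slope has at most $\rho$ factors, so their slopes differ by at most $2g\rho$.
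\end{proof}

\section{Twisting the last factor}\label{twist}

From here to the end of Section \ref{orth} we assume $n\ge2$, unless stated otherwise.

\subsection{Exterior products}

\begin{lemma}\label{box} If $F\in\cP_{n-1}(\phi)$ and $V$ is a stable sheaf on $Y$, then $F\boxtimes V\in\cP_n(\phi+\phi(V)-1)$.
\end{lemma}

\begin{proof} First let $(Z,\cP)$ be any stability condition on $T$, and let $\iota$ be the inclusion of the fibre over $y$. We check the hypothesis of (S4) by the argument of \cite[Section 2]{Li}. Let $E\in\cP(\phi)$, and let $G$ be the last HN factor of $\iota_*\cO\otimes E$. By (S3), $G(y)\cong G$. The triangle $E\to\iota_*\cO\otimes E\to E(-y)[1]$ shows that $E$ or $E[1]$ has a nonzero map to $G$. So $G$ has phase at least $\phi$.

Some autoequivalence of $D^b(Y)$ takes $\cO_y$ to $V$. Applying the above to the corresponding transform of $\sigma_n$, we see that the categories $\{F\mid F\boxtimes V\in\cP_n(\phi)\}$ define a stability condition. Its central charge is $-Z_1(V)Z_{n-1}$. By (S2), the lemma holds up to an even shift which depends only on $V$.

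We find the shift by taking $F=\cO_x$. For $V=\cO_y$ it is zero. For a vector bundle $V$ there are nonzero maps $\cO_x\boxtimes V\to\cO_{(x,y)}\to\cO_x\boxtimes V[1]$. So the phase of $\cO_x\boxtimes V$ is in $[0,1]$, and the shift is again zero.
\end{proof}

The functor $-\boxtimes V$ has right adjoint $R_V=\mathrm{pr}_*(-\otimes V^\vee)$ and left adjoint $R_V[1]$. The lemma therefore gives
\begin{equation}\label{RV}
R_V\big(\cP_n(\phi+\phi(V))\big)\subset\cP_{n-1}[\phi,\phi+1],\qquad\cP_n(\phi)|_y\subset\cP_{n-1}[\phi,\phi+1].
\end{equation}

\subsection{Comparison of phases} Let $R$ run either over the restrictions to all fibres, or over the functors $R_V$ for all stable $V$ of one class. In both cases, an object killed by every $R$ is zero. The next lemma is a monotone version of \cite[Lemma 8.11]{BMS}.

\begin{lemma}\label{mono} Let $(Z^j,\cQ_j)$, $j=0,1$, be stability conditions on $T$ such that $R(\cQ_j(\phi))\subset\cP_{n-1}[\phi,\phi+1]$ for all $R$ and $\phi$.

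a) If $RE\in\cP_{n-1}(>\theta)$ for all $R$, then $E\in\cQ_j(>\theta-1)$.

b) If $Z^1=Z^0+t\,Z_{n-1}\circ R$ with $t\ge0$, then $\cQ_0(>\theta)\subset\cQ_1(>\theta)$ for all $\theta$.
\end{lemma}

\begin{proof} a) Let $E'\to E\to G$ be the triangle of the last HN factor, and suppose that $G$ has phase $\psi\le\theta-1$. Then $RG\in\cP_{n-1}(\le\psi+1)$, so the map $RE\to RG$ is zero. Hence $RG$ is a summand of $RE'[1]\in\cP_{n-1}(>\psi+1)$. Thus $RG=0$ for all $R$, a contradiction.

b) By a), $\cQ_j(>\theta)\subset\cQ_{1-j}(>\theta-1)$. Taking orthogonals gives $\cQ_1(\le\theta)\subset\cQ_0(\le\theta+1)$. For $E\in\cQ_0(>\theta)$, form the triangle $E'\to E\to G$ with $E'\in\cQ_1(>\theta)$ and $G\in\cQ_1(\le\theta)$. Then $E'[1]\in\cQ_0(>\theta)$, and so
$$G\in\cQ_0(\theta,\theta+1]\cap\cQ_1(\theta-1,\theta],\qquad RG\in\cP_{n-1}(\theta,\theta+1].$$
If $G\ne0$, then $Z^0(G)+tZ_{n-1}(RG)$ and $Z^1(G)$ lie in opposite half-open half-planes. So $G=0$.
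\end{proof}

Fix an integer $s\ne0$. Let $\sigma'=(Z',\cP')$ be the image of $\sigma_n$ under the tensor product with a line bundle of degree $s$ on the last factor. Thus $Z'=Z_n-sZ_f$. Define $\kappa\in(0,1)$ and $\eta>0$ by
$$w:=-\tfrac s2+ia=|w|e^{i\pi\kappa},\qquad\eta=\min(\kappa,1-\kappa).$$

\begin{proposition}\label{compare} $\cP_n(\phi)\subset\cP'[\phi-\kappa+\eta,\ \phi-\kappa+1-\eta]$ for all $\phi$.
\end{proposition}

\begin{proof} The endpoints of the interval are $\phi$ and $\phi+1-2\kappa$. Suppose that $s>0$, so that $\kappa>\frac12$. We have $Z_n=Z'+sZ_f$. Lemma \ref{mono}, applied to the restrictions to fibres, gives $\cP'(>\phi)\subset\cP_n(>\phi)$. Hence $\cP_n(\phi)\subset\cP'(\le\phi)$.

Now let $V$ be stable of slope $b+\frac s2$. Then $\phi(V)=\kappa$ and $\phi(V(-s))=1-\kappa$. By \eqref{RV}, Lemma \ref{mono} applies to $R_V$ and the slicings $\cP_n(\cdot+\kappa)$ and $\cP'(\cdot+1-\kappa)$. Put
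$$\zeta=Z_p-(b+\tfrac s2)Z_f=\tfrac1{\rk V}Z_{n-1}\circ R_V.$$
Then $Z_n=\zeta-wZ_f$ and $Z'=\zeta+\bar wZ_f$, so
$$e^{-i\pi(1-\kappa)}Z'-e^{-i\pi\kappa}Z_n=\tfrac s{|w|}\,\zeta.$$
It follows that $\cP_n(\phi)\subset\cP'(\ge\phi+1-2\kappa)$. For $s<0$, the two stability conditions exchange roles in both applications of the lemma.
\end{proof}

\section{The dimension reduction}\label{red}

\subsection{A curve of autoequivalences} Let $B_0=Y\times\Pic^0(Y)$ and $B=B_0\times B_0$. Translations and the Poincar\'e bundles on the last two factors of $T$ define a family of symmetries $\Phi$ over $B$. We pull it back to any variety mapping to $B$.

On $H^*(Y,\mathbb Q)$, with the Euler pairing $\langle u,v\rangle=\int u^\vee v$, put $N_u(v)=\langle u,v\rangle u$. Let $o$ be the point class, and put
$$J_0=N_{1+bo}+a^2N_o=(1-b)N_1+bN_{1+o}+(a^2+b^2-b)N_o.$$
Explicitly, $J_0v=(\deg v-b\rk v)(1+bo)-a^2(\rk v)o$. Hence $Z_1\circ J_0=-iaZ_1$ and $\rk\circ J_0=\deg-b\rk$.

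Let $J$ be the sum of the actions of $J_0$ on the last two factors of $H^*(T,\mathbb Q)$. By \eqref{Zpf}, we have $Z_n\circ J=-2iaZ_n$, and
\begin{equation}\label{J}
Z_f\circ J=-iaZ_f+(Z_p-bZ_f)=Z_n,\qquad Z'\circ J=2\bar wZ_n.
\end{equation}

\begin{lemma}\label{num} There are a very ample divisor $H$ on $B$ and rational numbers $c_0$ and $c_1>0$ with the following property. If a curve $C\to B$ of genus $g$ has class $tH^3$, and $W$ is a perfect complex on $C$, then
$$\ch p_*(\Phi(F_C)\otimes W)=\big(\rk W\cdot(tc_1J+tc_0+1-g)+\deg W\big)\ch F.$$
\end{lemma}

\begin{proof} By Grothendieck--Riemann--Roch, for any curve in $B$ the formula holds with $tc_1J+tc_0$ replaced by an operator which depends linearly on $[C]\in H_2(B,\mathbb Q)$. We compute this operator for three elliptic curves in $B_0$.

For $\gamma_1=Y\times0$, the functor is $F\mapsto R\Gamma(F)\otimes\cO$, and we get $N_1$. For $\gamma_3=0\times\Pic^0(Y)$, it is the tensor product with a skyscraper sheaf in degree $1$, and we get $N_o$. Let $\gamma_2$ be the stabilizer of a line bundle $\cO(1)$ of degree $1$. By the seesaw principle, its family is that of $\gamma_1$ conjugated by $\otimes\,\cO(1)$, up to a line bundle on the base. So we get $N_{1+o}$ plus a scalar.

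These three curves have square $0$, and any two of them meet once. The class
$$\gamma=(1-b)\gamma_1+b\gamma_2+(a^2+b^2-b)\gamma_3$$
has $\gamma^2=2a^2>0$ and $\gamma\cdot\gamma_3=1$, so it is ample. Its operator is $J_0$ plus a scalar. Let $H$ be a very ample multiple of the sum of the two pull-backs of $\gamma$ to $B$. Then $H^3$ is a positive multiple of $\gamma\times0+0\times\gamma$.
\end{proof}

Fix a smooth curve $C\subset B$ of class $H^3$. For $m$ with $m^2c_0\in\mathbb Z$, we map $C$ to $B$ through multiplication by $m$, which gives the class $m^2H^3$. We twist the resulting family by a line bundle on $C$ of degree $g-1-m^2c_0$, and call the result $\Phi_m$. Put
$$\Psi_m(E)=p_*\Phi_m(E_C),\qquad\text{so that}\qquad\ch\Psi_m(E)=m^2c_1J\ch E.$$
Note that $g$ does not depend on $m$, and $\Psi_m$ does not depend on $s$.

\subsection{The main estimate}

\begin{proposition}\label{key} Fix $s\neq0$ and $\Lambda,\varepsilon>0$. For all large $m$, every $E\in\cP_n(\phi)$ with $|Z_n(E)|\le\Lambda$ satisfies $\Psi_m(E)\in\cP'[\phi-\kappa-\varepsilon,\phi-\kappa+\varepsilon]$.
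\end{proposition}

\begin{proof} \textbf{Step 0.} Choose an $\varepsilon$-dense set of admissible numbers, finite modulo $\mathbb Z$. It suffices to show, for one admissible $\theta$ and all large $m$, that
$$\phi<\psi\Rightarrow\Psi_m(E)\in\cP'(\le\theta),\qquad\phi>\psi\Rightarrow\Psi_m(E)\in\cP'(\ge\theta),$$
where $\psi=\theta+\kappa$.

Take $\A=\cP'(\theta,\theta+1]$, which is invariant by (S1). Let $r$ be a positive multiple of $\Imag(e^{-i\pi\theta}Z')$ with integer values. By \eqref{J},
$$\chi(\Phi_m(F_C))=m^2d(F),$$
where $d=c_1r\circ J$ is a positive multiple of $\Imag(e^{-i\pi\psi}Z_n)$. The values of $d$ lie in $\delta\mathbb Z$ for some $\delta>0$. Proposition \ref{compare} and \eqref{swap} give
\begin{equation}\label{incl}
D^{\ge1}\subset\cP_n(<\psi),\qquad D^{\le-1}\subset\cP_n(>\psi),\qquad\A\subset\cP_n(\psi-1,\psi+1).
\end{equation}

The support property bounds $|Z'(E)|$ in terms of $\Lambda$, and the $\sigma'$-phases of $E$ lie in an interval of length $1-2\eta$. So $F=H^0_\A(E)$ has $r(F)\le\rho$, where $\rho\ge1$ is independent of $E$ and $m$. By Lemma \ref{van}, $\Psi_m$ sends $\A$ to degrees $0$ and $1$.

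\textbf{Step 1.} Let $\phi<\psi$. Then $E\in D^{\ge0}$. A nonzero subobject $F'\subset F$ is an extension of $E$ by an object of $D^{\ge1}$. By \eqref{incl}, $F'\in\cP_n(\psi-1,\psi)$, so $d(F')\le-\delta$. This forces $r(F')>0$, since $\chi\ge0$ in rank $0$. Proposition \ref{GM} now gives
$$\mu^+(\Phi_m(F_C))\le-m^2\delta/\rho+2g\rho<1-g$$
for large $m$. By Lemma \ref{van}, $\Psi_m(F)\in D^{\ge1}$. Hence $\Psi_m(E)\in D^{\ge1}=\cP'(\le\theta)$.

\textbf{Step 2.} Let $\phi>\psi$. Then $E\in D^{\le0}$. A nonzero quotient $F''$ of $F$ is an extension of an object of $D^{\le-1}$ by $E$. So $F''\in\cP_n(\psi,\psi+1)$ and $d(F'')\ge\delta$. For large $m$ we get $\mu^-(\Phi_m(F_C))>g-1$. By Lemma \ref{van}, $H^1(\Psi_m(F))$ has $r=0$, that is, it lies in $\cP'(\theta+1)$. Hence $\Psi_m(F)$, and then $\Psi_m(E)$, lies in $\cP'(\ge\theta)$.
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem \ref{curve}] Take $\varepsilon$ small, and consider the functor $E\mapsto\Psi_m(E)|_y$ from $D^b(Y^n)$ to $D^b(Y^{n-1})$. By \eqref{J}, it multiplies the central charge by $m^2c_1$.

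Choose $s\ll0$ with $\kappa<\varepsilon$, and $s\gg0$ with $\kappa>1-\varepsilon$. Take $m$ large enough for both. For $E$ as in Proposition \ref{key}, the inclusion \eqref{RV} gives
$$\Psi_m(E)|_y\in\cP_{n-1}[\phi-\kappa-\varepsilon,\ \phi-\kappa+1+\varepsilon]$$
for both values of $\kappa$. Therefore $\Psi_m(E)|_y\in\cP_{n-1}[\phi-2\varepsilon,\phi+2\varepsilon]$.

Its HN factors satisfy $|Z_{n-1}|\le m^2c_1\Lambda/\cos2\pi\varepsilon$. So we can repeat the construction with this new bound. After $n-1$ steps we reach $Y$, with total error $2(n-1)\varepsilon$. Finally we precompose with $\pi^*f_*$. The kernel of the composite is pulled back from $\mathbb P^n\times Y$, so it is perfect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{serre}] Since $I$ has length less than $1$, the HN factors of the objects $E$ in question have bounded $|Z|$. Theorem \ref{curve} gives $\Theta$ with $\Theta(E)\in\cP_1(\theta,\theta+1)$ for all these $E$.

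As $\theta$ is admissible, there is a stable object $V\in D^b(Y)$ of phase $\theta$. By Serre duality, $R\!\Hom(V,\Theta(E))$ is concentrated in degree $0$. The functor $R\!\Hom(V,\Theta(-))$ has the form $R\Gamma(X,-\otimes W)$ with $W$ perfect. Formula \eqref{class} follows from $a\,\chi(V,-)=\Imag(\overline{Z_1(V)}\,Z_1(-))$.
\end{proof}

\section{Orthogonal objects}\label{orth}

\subsection{The set-up} We return to a general pair $(\A,r)$ as in Subsection \ref{APsec}, and put $d=r\circ J$.

\begin{proposition}\label{exact} Let $F\in\A$ have $\rho=r(F)>0$ and $d(F)=0$. Suppose that $r(F')>0$ and $d(F')\le0$ for all nonzero $F'\subset F$. Then there are a smooth curve $C\subset B$, whose class is a multiple of $H^3$, and a perfect complex $W$ on $C$ of positive rank, such that all cohomology objects of $p_*(\Phi(F_C)\otimes W)$ have $r=0$.
\end{proposition}

Choose a finite map $B\to\mathbb P^4$ given by sections of $H$. Put $\Pi=|\cO_{\mathbb P^4}(e)|^3$. Let $S\subset B\times\Pi$ be the incidence variety, with projection $q\colon S\to\Pi$. It is a fibre product of three copies of $\mathbb P(K_e)\to B$, where
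$$K_e=\ker\big(H^0(\mathbb P^4,\cO(e))\otimes\cO\to\cO(e)\big).$$
Let $U\subset\Pi$ be the open set over which the fibres $C_u$ are smooth curves, and let $g$ be their genus.

We compute $\chi$ and $\mu$ of objects of $\A_S$ on a fibre $C_u$. By (A3) for the heart $\A_B$, finitely many given objects of $\A_S$ and $\A_U$ restrict to objects of the hearts for a dense set of $u$. We call such $u$ \textit{good}. In particular, $\chi\ge0$ in rank $0$, and HN filtrations exist in $\A_S$.

Put $M=\Phi(F_S)$ and $\mu_0=\mu(M)$. Lemma \ref{num} gives
\begin{equation}\label{sub}
\chi(\Phi(F'_S))=\mu_0r(F')+e^3c_1d(F')\le\mu_0r(F')\qquad\text{for }F'\subset F.
\end{equation}

\subsection{The Flenner-type statement}

\begin{lemma}\label{tensor} Let $K$ be a vector bundle on $S$ which is semistable on the general fibre $C_u$, of slope $\beta$. If $N,Q\in\A_S$ satisfy $\mu^-(N)+\beta>\mu^+(Q)$, then $\Hom(N\otimes K,Q)=0$.
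\end{lemma}

\begin{proof} In this proof we use $\deg/\rk$ as the slope, where $\deg=\chi+(g-1)\rk$. On a cover we divide degrees by the degree of the cover.

Over the generic fibre of $q$, the class $c_1(\cO(1))+\beta\cdot[\text{fibre}]$ on the bundle of lines $\mathbb P(K)$ is nef, with top power $0$. Take a complete intersection curve for a multiple of a nearby ample class, and pass to its Galois closure. After shrinking $U$, we get a finite flat Galois cover $\varpi\colon S'\to q^{-1}(U)$, with $S'$ smooth and with group $G$. The conjugates of the tautological line give a generically surjective map $\bigoplus L_j\to\varpi^*K$, where the slopes of the line bundles $L_j$ are as close to $\beta$ as we wish.

A nonzero map $N\otimes K\to Q$ has image of positive rank, since $Q$ is torsion-free. It therefore induces a nonzero map $\varpi^*N\otimes L_j\to\varpi^*Q$ for some $j$. So it suffices to check that $\varpi^*$ preserves semistability in finite slope.

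It preserves torsion-freeness, because $\varpi_*\varpi^*$ is a tensor product with a vector bundle. Let $P$ be semistable, and let $N'$ be the first HN factor of $\varpi^*P$. It is $G$-invariant. Put $N_1=(\varpi_*N')^G\subset P$. On an unramified fibre we see that $\rk N_1=\rk N'$. The quotient $P/N_1\subset\varpi_*(\varpi^*P/N')$ is torsion-free. So the rank $0$ subobject $N'/\varpi^*N_1$ of $\varpi^*(P/N_1)$ vanishes. Thus $N'=\varpi^*N_1$ does not destabilize.
\end{proof}

\begin{lemma}\label{flenner} For $e\gg0$, every subobject $N\subset M$ has $\chi(N)\le\mu_0\rk N$.
\end{lemma}

\begin{proof} We follow \cite{Fle}. Suppose that the statement fails. Let $N$ be the part of the HN filtration with slopes $>\mu_0$, and put $Q=M/N$. Then $\chi(N)>\mu_0\rk N$. By Lemma \ref{horiz}, (A3) and \eqref{sub}, we get a contradiction once we show that $\Hom(N,Q\otimes\Omega_S)=0$.

\textbf{Step 1.} The degree of an object of $\A_S$ on a curve mapping to $S$ is an integer, and it depends linearly on the class of the curve. Lift a curve of class $H^3$ from $B$ to $S$. Subtract lines in the fibres of $S\to B$ to make its three degrees on $\Pi$ zero. The class of $C_u$ is $e^3$ times the resulting class. So all degrees on $C_u$ are divisible by $e^3$, and
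$$\mu^-(N)-\mu^+(Q)\ge e^3/\rho^2.$$

\textbf{Step 2.} Fix $j$ with $jH^4/\rk K_j<1/\rho^2$. The bundle $K_j$ is semistable on $\mathbb P^4$, and for $e\gg0$ it is semistable on a general complete intersection curve \cite{Fle}. So it is semistable on the general $C_u$, where its slope is greater than $-e^3/\rho^2$.

The bundle $K_e$ is a quotient of a sum of copies of $K_j$. Hence $T_{S/B}$ is a quotient of a sum of twists of $K_j$ by line bundles from $\Pi$. Lemma \ref{tensor} gives $\Hom(N,Q\otimes\Omega_{S/B})=0$. Since $\Omega_B$ is trivial, we are done.
\end{proof}

\subsection{Generic matrices} Fix such an $e$. Put $D=H\cdot C_u$ and $h(k)=\chi(M(k))=\rho(\mu_0+kD)$. For $l>k$, put $V=H^0(B,\cO(l-k))$. The next lemma follows \cite{ACK}.

\begin{lemma}\label{kron} For $l\gg k\gg0$, the following holds on every $C=C_u$. Let $P\subset H^0(p_*M|_C(k))$ satisfy $h(k)\,r(V\cdot P)<h(l)\,r(P)$. Then the image $M'$ of $P_C(-k)\to M|_C$ has positive rank and $\mu(M')>\mu_0$.
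\end{lemma}

\begin{proof} By Proposition \ref{GM}, $\mu^+(M|_C)\le\mu_1:=\mu_0+2g\rho$. So $M'$ is torsion-free, of some rank $\rho'>0$.

For $l\gg k$, the space $V$ separates any $t=(l-k)D-2g+1$ points $c_i\in C$. Then $V\cdot P$ surjects onto $\bigoplus M'|_{c_i}$, so $r(V\cdot P)\ge t\rho'$. As $l\to\infty$, we have $t/h(l)\to1/\rho$. Since $\rho\,r(P)$ and $\rho'h(k)$ are integers, the hypothesis gives
\begin{equation}\label{big}
h^0(M'(k))\ge r(P)\ge\rho'(\mu_0+kD).
\end{equation}

A semistable $N$ of finite slope $\mu$ has $h^0(N)\le\max(\mu,g)\rk N$. This follows from Lemma \ref{van}, after a twist by an effective divisor if $\mu\le g-1$. If $\mu^-(M'(k-1))\le g-1$, we get
$$h^0(M'(k))\le(\rho'-1)(\mu_1+kD)+\rho(g+D),$$
which contradicts \eqref{big} for $k\gg0$. Hence $h^1(M'(j))=0$ for $j\ge k-1$, and \eqref{big} gives $\mu(M')\ge\mu_0$.

Suppose that equality holds. Then $r(P)=h^0(M'(k))$. A base point free pencil gives a sequence $0\to\cO(-1)\to\cO^2\to\cO(1)\to0$ on $C$. It shows that $r(V\cdot P)=h^0(M'(l))=r(P)h(l)/h(k)$, contrary to the hypothesis.
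\end{proof}

\begin{proof}[Proof of Proposition \ref{exact}] By (A1) we may assume that $P_k=q_*M(k)$ and $P_l=q_*M(l)$ lie in $\A_U$. Let $\mathcal B_\nu$ be the space of matrices with entries in $V$ which define maps
$$P_k^{\oplus h(l)\nu}\longrightarrow P_l^{\oplus h(k)\nu}.$$
The two sides have the same rank. Let $\delta_\nu$ be the least rank of the cokernel of such a map.

If $\delta_\nu=0$, we are done. Indeed, take a matrix which achieves this, and a good $u$. The matrix defines the required complex $W=[\cO(k)^{h(l)\nu}\to\cO(l)^{h(k)\nu}]$ on $C_u$, in degrees $0,1$. To find such a $\nu$, we adapt the regularity lemma and the Wong sequences of \cite{IQS}.

\textbf{Step 1.} We claim that $\nu$ divides $\delta_\nu$. First, an object $Q$ of the heart over any base satisfies $r(H^0(Q|_x))\ge\rk Q$ at every point $x$, with equality on a dense set by (A3). To see the inequality, join $x$ by a smooth curve to a point $x'$ with $Q|_{x'}\in\A$. Let $Q'$ be $H^0$ of the pull-back to this curve. Then $Q'|_{x'}=Q|_{x'}$, so $\rk Q'=\rk Q$, while $Q'|_x$ lies in degrees $-1,0$.

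It follows that $\delta_\nu=\rk Q$, where $Q$ is the universal cokernel on $U\times\mathcal B_\nu$. Choose $x,y\in\mathrm{GL}_\nu$ with $xy=\xi yx$, where $\xi$ is a primitive $\nu$-th root of unity. They act on $\mathcal B_\nu=\mathcal B_1\otimes\operatorname{End}(\mathbb C^\nu)$ by conjugation, and this action lifts to $Q$. So they induce automorphisms of $Q|_{(u,0)}$ with the same commutation rule. The generalized eigen-summands of $x$ are permuted by $y$ in cycles of length $\nu$. This proves the claim.

\textbf{Step 2.} By Step 1, we can choose $\nu$ minimizing $\delta_\nu/\nu$. Suppose that $\delta_\nu>0$, and let $\beta\in\mathcal B_\nu$ achieve it. We work in the quotient of $\A_U$ by the objects of rank $0$. For $\beta_1,\dots,\beta_j\in\mathcal B_\nu$, let $L_j$ be the kernel of
$$(x_0,\dots,x_j)\longmapsto(\beta x_0,\ \beta x_1-\beta_1x_0,\ \dots,\ \beta x_j-\beta_jx_{j-1}).$$
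This map lies in $\mathcal B_{(j+1)\nu}$, so $\rk L_j\ge(j+1)\delta_\nu$. Each projection $L_j\to L_{j-1}$ has kernel $\ker\beta$, of rank $\delta_\nu$. Hence all these projections are surjective.

Let $L$ be the sum of the images of all the $L_j$ under the last coordinate, over all sequences $(\beta_i)$. It contains $\ker\beta$, and surjectivity gives $\mathcal B_\nu L\subset\beta L$. Thus $\rk\mathcal B_\nu L<\rk L$. Let $P\subset P_k$ be the sum of the projections of $L$. Then $L\subset P^{\oplus h(l)\nu}$ and $\mathcal B_\nu L=(V\cdot P)^{\oplus h(k)\nu}$, so
$$h(k)\rk(V\cdot P)<h(l)\rk P.$$
By Lemma \ref{kron} at a good $u$, the image of $q^*P(-k)\to M$ has positive rank and slope $>\mu_0$. It extends to $S$, which contradicts Lemma \ref{flenner}.
\end{proof}

\subsection{The proof of Theorem \ref{faltings}} The phase $\theta$ is admissible, since $Z(E)\in\mathbb Q(i)$. It suffices to treat $E\in\cP_n(\theta)$ on $Y^n$, and we use induction on $n$. For $n=1$, take $R\!\Hom(V,-)$, where $V$ is stable of phase $\theta$ and is not a stable factor of $E$.

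Let $n\ge2$. Take for $\A$ the heart over the base $Y$ obtained from $\cP_{n-1}(\theta,\theta+1]$. It is invariant by (S1) and Lemma \ref{fibre}. Let $r$ be a positive multiple of $\Imag(e^{-i\pi\theta}Z_f)$ with integer values. By \eqref{J}, $d$ is the same multiple of $\Imag(e^{-i\pi\theta}Z_n)$. From \eqref{RV} and Lemmas \ref{fibre} and \ref{mono}a) we get
$$\cP_n(>\theta)\subset D^{\le0}\subset\cP_n(>\theta-1),\qquad\cP_n(\le\theta-1)\subset D^{\ge1}\subset\cP_n(\le\theta).$$
So $E$ has only the cohomology objects $E^0$ and $E^1$.

As in Proposition \ref{key}, every subobject of $E^0$ lies in $\cP_n(\theta-1,\theta]$, and so has $d\le0$. The triangle $E\to E^1[-1]\to E^0[1]$ shows that $E^1\in\cP_n(\theta+1)$. Hence $d(E^1)=d(E^0)=0$, and $r(E^1)=0$ by \eqref{RV}.

Let $E'\subset E^0$ be the largest subobject with $r=0$. Since $\chi\ge0$ in rank $0$, Lemma \ref{num} gives $d(E')=0$. So $F=E^0/E'$ is zero or satisfies the hypotheses of Proposition \ref{exact}. In the second case, we take $(C,W)$ from that proposition and put $\Psi=p_*(\Phi((-)_C)\otimes W)$. The equality $r(\Psi F)=0$ forces the scalar term in Lemma \ref{num} to vanish. If $F=0$, we take any $(C,W)$ with $\rk W>0$ for which this term vanishes. In both cases, $Z_f\circ\Psi$ is a positive multiple of $Z_n$.

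For $E'$ and $E^1$, the family over $C$ has $\rk=\chi=0$. By Lemma \ref{van}, each of its twists by a line bundle has $h^0=h^1=0$. As $W$ is an extension of shifts of line bundles, all cohomology objects of $\Psi(E)$ have $r=0$.

Choose $y$ by (A3). Then $\Psi(E)|_y$ is an extension of shifts of finitely many objects of $\cP_{n-1}(\theta)$. We apply the induction hypothesis to their direct sum, and compose the resulting functor with $\Psi(-)|_y$. \qed

\section{Transition to moduli}\label{mod}

\subsection{The case of $\A_b$}

\begin{proof}[Proof of Theorem \ref{tilt}] The Gieseker HN factors of the cohomology sheaves of the objects of $\mathcal E$ form a bounded family \cite[Section 2.3]{HL}. Let $j$ bound the dimension of its parameter space. The factors of $H^{-1}(E)$ are torsion-free of slope $\le b$; we call them \textit{low}. Those of $H^0(E)$ are torsion or have slope $>b$; we call them \textit{high}.

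Put $q_F=\chi(F(l))/\chi(F(k))$. For $l\gg k\gg0$, there is a rational number $q$ with $q_F>q$ for all low $F$ and $q_F<q$ for all high $F$. We may assume that all $F(k)$ and $F(l)$ have no higher cohomology. A matrix of sections of $\cO(l-k)$ gives a map
$$H^0(F(k))^{\oplus u}\longrightarrow H^0(F(l))^{\oplus v}.$$
By \cite[Theorem 7.2]{ACK}, for each $F$ some matrix $\beta_F$ with $u/v=q_F$ makes this map bijective. Bijectivity is an open condition, so finitely many matrices suffice.

We want one matrix with $u/v=q$ which is injective for all low $F$ and surjective for all high $F$. Multiplication by a nonzero polynomial of degree $\le j$ is an injection $\mathbb C^\nu\to\mathbb C^{\nu+j}$. Tensor $\beta_F$ with this map if $F$ is low, and with its transpose if $F$ is high. For $v$ large and divisible, we can pad the result with zeros to the size $(u,v)=(qv,v)$.

So, for each $F$, the matrices which fail form a closed cone that meets a linear space of dimension $j+1$ only in $0$. This cone has codimension greater than $j$. Hence a general matrix works for all $F$ at once.

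It defines $W=[\cO(k)^u\to\cO(l)^v]$, in degrees $0,1$. The complex $R\Gamma(F\otimes W)$ lies in degree $1$ for low $F$ and in degree $0$ for high $F$. It is nonzero, because $q\ne q_F$.
\end{proof}

\subsection{An application}

\begin{proof}[Proof of Corollary \ref{framing}] a) Enlarge $\mathcal E$ by the kernels, images and cokernels of the morphisms between its members.

In the case of $\A_b$, the new set is still bounded. Indeed, these objects are obtained by forming cones and truncating cohomology sheaves along their HN filtrations. So Theorem \ref{tilt} applies.

In the other case, the abelian category of $\tau$-semistable objects of the given phase lies in $\cP(I)$. Here $\sigma=(Z,\cP)$ is standard, and $I$ is closed of length less than $1$. Hence $|Z|$ is bounded on all subquotients of members of $\mathcal E$, and Theorem \ref{serre} applies. By \eqref{class}, the resulting functor kills no nonzero object of the enlarged set.

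In both cases the vanishing passes to extensions, which gives exactness. The functor sends the image of a morphism to the image of the induced linear map, so it is faithful on $\mathcal E$. For a family $E$, the direct image of $E\otimes W$ is a perfect complex whose fibres lie in degree $0$. So it is a vector bundle of rank $\chi(E\otimes W)$, compatible with base change.

b) By \cite{LLL}, the stack $\mathfrak M$ is of finite type and has a proper good moduli space $\mathsf M$. By \cite{Proj}, $\mathsf M$ is projective. Let $\mathcal R$ be the frame bundle of the vector bundle from a). Automorphism groups act faithfully on its fibres, so $\mathcal R$ is an algebraic space and $\mathfrak M=[\mathcal R/\mathrm{GL}_N]$.

The composite $\mathcal R\to\mathfrak M\to\mathsf M$ is cohomologically affine, hence affine \cite[Proposition 3.3]{Alp}. So $\mathcal R$ is a quasi-projective scheme. The pull-back of an ample line bundle on $\mathsf M$ is an ample linearization. Every point of $\mathcal R$ is semistable for it, and the GIT quotient is $\mathsf M$.
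\end{proof}

\end{document}
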